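\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bZ}{{\mathbf Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{voi}[thm]{}

\begin{document}

\title[Simultaneous resolution in higher dimensions]{Simultaneous resolution of versal families in higher dimensions, and the exception of $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14B05, 14B07, 14E15, 32S30, 32S45}
\keywords{Simultaneous resolution, semiuniversal deformation, simple singularity, minuscule weight}

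\begin{abstract}
We determine the isolated complete intersection singularities of dimension $n\ge 3$ whose semiuniversal deformation acquires a projective simultaneous resolution after a finite base change, when the smooth fibers are allowed to be blown up. This happens if and only if $n$ is even and the singularity is of type $A$, $D$, $E_6$ or $E_7$. Thus the theorem of Brieskorn and Tjurina on surfaces extends to all even dimensions, except that it fails for $E_8$. The reason is that a projective simultaneous resolution determines a minuscule weight. The family of an even-dimensional $E_8$ singularity does have a simultaneous alteration of degree two, and the remaining singularities have no simultaneous alteration of any degree.
\end{abstract}
\maketitle

\section*{Introduction}

By Hironaka's theorem each member of a family of complex singularities can be resolved. Usually these resolutions cannot be chosen so as to form a smooth family. One would like to know when they can, at least after a finite change of the parameter space. The weakest form of this requirement is Teissier's {\it very weak simultaneous resolution} \cite{Te}: a proper map to the total space from a space that is smooth over the base, bimeromorphic on every fiber. Here we simply call it a simultaneous resolution.

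In \cite{ENV} the question is studied for resolutions produced by a fixed algorithm. Nobile (\cite{N1}, \cite{N2}) extended that theory to non-reduced parameter spaces, and proved that its different definitions agree over a regular base. These results describe when the algorithmic resolution of a fiber spreads over the family. They leave open whether some other resolution does. For surfaces this is well understood. By the work of Atiyah, Brieskorn, Tjurina and Grothendieck, the semiuniversal deformation of a rational double point has a simultaneous resolution over a Galois cover of its base, the group being the corresponding Weyl group (\cite{At}, \cite{B1}, \cite{B2}, \cite{Tj}, \cite{Sl}). For other surface singularities see \cite{Ar} and \cite{La}.

In higher dimension the known results on smoothings are mostly negative. The total space of a smoothing of an isolated hypersurface singularity of dimension at least three is factorial. So there is no simultaneous resolution that leaves the smooth fibers unchanged (cf. \cite{KM}, 4.27). Voisin \cite{Vo} found Hodge-theoretic obstructions to filling in even-dimensional Lefschetz degenerations, and Kuznetsov \cite{Ku} constructed a categorical substitute for a simultaneous resolution of such degenerations. None of this excludes resolutions that blow up the smooth fibers too. Example \ref{E:node} shows that these exist already for a node.

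The purpose of this paper is to settle the question for versal families. Let $X_0$ be an isolated complete intersection singularity of dimension $n\ge3$, and consider its semiuniversal deformation up to finite base change. We prove the following (Theorem \ref{T:main}).
\begin{itemize}
\item {\it A projective simultaneous resolution exists if and only if $n$ is even and $X_0$ is of type $A_\mu$, $D_\mu$, $E_6$ or $E_7$.}
\item {\it If $n$ is even and $X_0$ is of type $E_8$, there is still a simultaneous alteration of degree two.}
\item {\it In all other cases there is no simultaneous alteration.}
\end{itemize}

The main point is the failure for $E_8$, which has no counterpart for surfaces. The alteration of degree two shows that the usual obstructions, coming from monodromy and rational cohomology, cannot detect it. We must also rule out all resolutions, over arbitrarily ramified covers of the base. We show that over a point of type $A_1$ or $A_2$ any simultaneous resolution has a distinguished fiber component, of dimension exactly $n/2$. Its transversal slices give linear forms on the vanishing homology. A relatively ample sheaf selects some of these forms, and they fit together into a non-zero linear form on the root lattice with values $0,\pm1$ on the roots. For $E_8$ there is no such form. Projectivity is used only in this last step. In dimension four we can do without it; for $n\ge 6$ we do not know whether $E_8$ has a non-projective simultaneous resolution.

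There are six sections. Section \ref{S:F} contains the definitions and a review of simple singularities. In section \ref{S:C} we construct the resolutions and the alteration. The construction adapts Brieskorn's method of blowing up Weil divisors on families of surfaces (\cite{B1}; see also \cite{CM}). In section \ref{S:N} we dispose of odd dimensions and of singularities that are not simple. The distinguished component is studied in section \ref{S:P}, and the case of $E_8$ in section \ref{S:E}, which ends with the main theorem. Section \ref{S:X} gives the sharper statement in dimension four, and explains why no canonical algorithm produces our resolutions.

\section{Families and simultaneous resolutions}\label{S:F}

\begin{voi}\label{V:conv}
We work with complex analytic spaces. Germs are replaced by small representatives, which we shrink when necessary. The fiber of $X\to T$ at $t$ is $X_t$, and {\it $T$-smooth} means smooth over $T$. The letter $\Delta$ denotes a disc. An {\it icis} is a singular germ which is a complete intersection with an isolated singularity. A {\it node} is a singularity of type $A_1$. For Milnor fibers, monodromy and versality we refer to \cite{AGV} and \cite{Lo}.

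We shall use two theorems of Grothendieck. A local complete intersection ring which is regular in codimension $\le3$ is factorial (\cite{Gr}, XI, 3.14). A principal hypersurface in an irreducible germ of dimension $e$ remains connected after removing a closed analytic subset of dimension $<e-2$ (\cite{Gr}, XIII, 2.1).
\end{voi}

\begin{Def}\label{D:sr}
Let $X\to T$ be flat with reduced fibers. A {\it simultaneous alteration} of degree $e\ge 1$ is a proper morphism $\pi:Y\to X$ such that $Y$ is $T$-smooth and, for every $t$, the map $\pi_t:Y_t\to X_t$ is an $e$-sheeted covering over a dense Zariski open set whose preimage is dense. If $e=1$ we speak of a {\it simultaneous resolution}. Both notions are stable under base change.

Let $X_0$ be an icis with semiuniversal base $S$. We say that $X_0$ satisfies {\it condition (SA)} if the pull-back of the semiuniversal deformation by some finite surjective map of germs $T\to S$ has a simultaneous alteration. It satisfies {\it condition (SR)} if some such pull-back has a simultaneous resolution $\pi$ which is a projective morphism.
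\end{Def}

\begin{rem}\label{R:basic}
(a) We may take $T$ normal, hence irreducible, and then $T\to S$ is open. Let $p$ be a singular point of a nearby fiber. By openness of versality, $S$ is locally the product of the semiuniversal base of $p$ and a smooth factor. So both conditions pass from $X_0$ to $p$. Moreover, every deformation of $p$ over a disc is induced by a disc in $T$, after a substitution $t\mapsto t^N$.

(b) Cut $X$ by a small ball whose boundary is transversal to $X_0$ and to $\pi_0$. By Ehresmann's argument, $Y\to T$ is then topologically trivial near $0\in T$.
\end{rem}

\begin{voi}\label{V:ade}
{\it Simple singularities.} Let $R$ be an irreducible root system of type $A$, $D$ or $E$. Let $\fh$ be the germ at $0$ of the complex vector space on which the roots are linear forms. The semiuniversal base of the rational double point of type $R$ is the quotient of $\fh$ by the Weyl group, and the Weyl group is the monodromy group. The family induced over $\fh$ has the form
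$$\Sigma:\quad x^2+g(y,z,t)=0,\qquad t\in\fh .$$
It has a projective simultaneous resolution $\widetilde\Sigma\to\Sigma$, which is the minimal resolution on each fiber (\cite{B2}, \cite{Sl}). The corresponding family for the simple singularity of type $R$ and dimension $n=2m$ is
$$(1)\qquad X:\quad x^2+g(y,z,t)+u_1v_1+\cdots+u_{m-1}v_{m-1}=0 .$$
It has the following properties.

(a) The singular points $p$ of $X_t$ correspond to the irreducible components $R_p$ of the root system $\{\beta\in R:\beta(t)=0\}$, and $p$ is of type $R_p$. The point $p_\beta(t)$ whose root system contains $\beta$ depends continuously on $t\in\{\beta=0\}$.

(b) The groups $H_n(X_t,\bZ)$ of the smooth fibers form the constant local system $\bZ R$, and the vanishing homology of $p$ is the sublattice $\bZ R_p$.

For surfaces these facts are read off from $\widetilde\Sigma$, where the exceptional curves over $p$ form a base of $R_p$. The general case follows by suspension.
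\end{voi}

\section{Constructions}\label{S:C}

In this section $n=2m\ge4$. Let $X=\{F=0\}$ be a hypersurface in a $T$-smooth space, and let $C\subset X$ be $T$-smooth. We blow up $C$ in the ambient space and divide $F$ once by the equation of the exceptional divisor. The resulting hypersurface is the {\it controlled transform} of $X$. In the language of \cite{N2}, we transform the basic object $(F,1)$, but we impose no normal crossings condition. For all our centers $F$ has order one along each $C_t$. Hence the controlled transform is, on each fiber, the blowing-up of $X_t$ along $C_t$.

\begin{exa}\label{E:node}
Let $X$ be $(x-\sigma)(x+\sigma)+\sum u_iv_i=0$, over the $\sigma$-line, and let $C=\{x-\sigma=0,\ u=0\}$. In the chart where $u_i$ defines the exceptional divisor, the new equation is $v_i$ plus terms not involving $v_i$. In the chart $e=x-\sigma$, $u=eu'$, it is $e+2\sigma+\sum u_i'v_i=0$. So the controlled transform is a simultaneous resolution.
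\end{exa}

\begin{pro}\label{P:alt}
For every $R$, the family \ref{V:ade}\,(1) has a projective simultaneous alteration of degree two.
\end{pro}

\begin{proof}
The map $(y,z,t):\widetilde\Sigma\to\bC^2\times\fh$ is projective, and generically of degree two on each fiber over $\fh$. Pull back the flat map $X\to\bC^2\times\fh$ along it. If $\sigma$ is the function on $\widetilde\Sigma$ given by the first coordinate of $\Sigma$, then $g=-\sigma^2$ there. So we obtain the pull-back by $\sigma$ of the family in \ref{E:node}. Its controlled transform is smooth over $\widetilde\Sigma$, hence over $\fh$.
\end{proof}

Let us call a deformation $\Sigma=\{f=0\}\subset\bC^3\times\fh$ of a rational double point $\Sigma_0$ {\it admissible} if $\Sigma_0$ is not of type $E_8$, the general fiber is smooth, and the monodromy on its homology is trivial. We do not require that $\Sigma_0$ have type $R$.

\begin{lem}\label{L:surf}
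Let $\Sigma$ be admissible, and let $\Gamma\subset\Sigma_0$ be a germ of dimension $\le1$. There is an $\fh$-smooth germ $C\subset\Sigma$ of relative dimension one with $C_0\cap\Gamma=\{0\}$. The controlled transform $\Sigma'$ has fiber $\bP^1$ over the origin. The singular points of $\Sigma'_0$ are rational double points, the sum of their Milnor numbers is less than the Milnor number of $\Sigma_0$, and $\Sigma'$ is admissible at each of them.
\end{lem}

\begin{proof}
Since the monodromy is trivial, the classifying map of $\Sigma$ lifts to the Weyl cover of the semiuniversal base of $\Sigma_0$. Indeed, it lifts off the discriminant, and the lift extends by Riemann's theorem. So there is a simultaneous minimal resolution $\widetilde\Sigma$.

The maximal ideal of $\Sigma_0$ cuts out the fundamental cycle on $\widetilde\Sigma_0$. As the type is not $E_8$, some exceptional curve has coefficient one in this cycle. A curve germ transversal to it at a general point is therefore embedded in $\Sigma_0$, and is not contained in $\Gamma$. Extend it to an $\fh$-smooth germ in $\widetilde\Sigma$, and let $C$ be the image.

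Write $I(C)=(g_1,g_2)$ and $f=g_1h_1+g_2h_2$. In the blowing-up, with $(a_1:a_2)=(g_1:g_2)$, the equation of $\Sigma'$ is $a_1h_1+a_2h_2=0$. Hence $\Sigma'\to\Sigma$ is an isomorphism over the smooth points of the fibers, and has fiber $\bP^1$ over the origin. The ideal of $C_0$ in $\Sigma_0$ is reflexive, so it becomes invertible on $\widetilde\Sigma_0$ (\cite{AV}, Lemma 1.1). Thus $\widetilde\Sigma_0$ dominates $\Sigma'_0$. By adjunction, a generator of $\omega_{\Sigma_0}$ generates $\omega_{\Sigma_0'}$. It has no poles on $\widetilde\Sigma_0$, so the conductor of $\Sigma'_0$ is trivial and $\Sigma_0'$ is normal. Therefore $\Sigma'_0$ arises from $\widetilde\Sigma_0$ by contracting all the exceptional curves but one.

This gives the assertions on the singular points, none of which can be of type $E_8$. Their Milnor lattices are non-degenerate, so they inject into $H_2(\Sigma'_t)=H_2(\Sigma_t)$ for general $t$. Hence their monodromy is trivial.
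\end{proof}

\begin{pro}\label{P:res}
If $R\ne E_8$, the family \ref{V:ade}\,(1) has a projective simultaneous resolution. It is obtained by a sequence of blowing-ups with $\fh$-smooth centers of relative dimension $m$.
\end{pro}

\begin{proof}
We construct successive controlled transforms $X'\to X$. Let $\Phi$ be the fiber of $X'$ over the origin. We require that $X'$ be $\fh$-smooth along $\Phi$ except at finitely many points, and that at each of these there be relative coordinates $x,y,z,u,v$ such that:

(i) $X'$ is $f(x,y,z,t)+\sum u_iv_i=0$, where $\Sigma=\{f=0\}$ is admissible;

(ii) $\Phi\cap\{u=0\}\subset\Gamma\times\{u=v=0\}$, where $\Gamma\subset\Sigma_0$ has dimension $\le1$.

This holds for $X'=X$. At one of the exceptional points take $C=\{g_1=g_2=0\}$ as in \ref{L:surf}, and consider the center $\{g_1=g_2=0,\ u=0\}$. By (ii), this germ meets $\Phi$ in one point. So, after shrinking $X$, it is a closed subspace of $X'$ and can be blown up.

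In the chart of $u_i$ the new equation is $v_i$ plus terms not involving $v_i$, and the transform is $\fh$-smooth. In the chart of $g_j$, where $u=g_ju'$, the equation is
$$f/g_j+\sum u_i'v_i=0 .$$
By \ref{L:surf}, (i) holds again. So does (ii), with $\Gamma$ replaced by its preimage in $\Sigma_0'$. The sum of the Milnor numbers has dropped. After finitely many steps $X'$ is $\fh$-smooth along $\Phi$, hence over a neighborhood of the origin.
\end{proof}

\section{Some consequences of condition (SA)}\label{S:N}

\begin{pro}\label{P:simple}
An icis of dimension $n\ge3$ that satisfies (SA) is a simple hypersurface singularity of even dimension.
\end{pro}

\begin{proof}
Suppose that $n$ is odd. Every icis deforms to a node. By \ref{R:basic}, some family $X=\{x_0^2+\cdots+x_n^2=t^N\}$ has a simultaneous alteration $\pi:Y\to X$, say of degree $e$. Take $t\neq0$ and $0\ne\gamma\in H^n(X_t,\bQ)$. By \ref{R:basic}\,(b), the class $\pi_t^*\gamma$ extends to $Y$. The Gysin image of this extension in $H^n(X\setminus\{0\},\bQ)$ restricts to $e\gamma$ on $X_t$. But the total space $X$ is smooth or of type $A_{N-1}$, of even dimension. So its link is a rational homology sphere, and $H^n(X\setminus\{0\},\bQ)=0$. This is a contradiction.

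Now let $n$ be even, and let $V=H_n(X_t,\bQ)$ be the homology of the Milnor fiber. It is a quotient of $H_n(Y_t,\bQ)$, which is constant over $T$. Thus a subgroup of finite index of the monodromy group $G$ acts trivially, and $G$ is finite. Therefore $V=V^G\oplus\sum_{g\in G}(g-1)V$. By the Picard--Lefschetz formula the first summand is the radical of the intersection form. The second contains the vanishing cycles, which span $V$. So the form is non-degenerate, that is, the link is a rational homology sphere. By \ref{R:basic}\,(a) the same is true for every singularity to which $X_0$ deforms.

A hypersurface singularity that is not simple deforms to one of the parabolic singularities $\widetilde E_6,\widetilde E_7,\widetilde E_8$, whose forms are degenerate in even dimension \cite{AGV}. Suppose that $X_0$ is not a hypersurface. By adding small linear and quadratic terms to its equations, we deform it to a singularity given in $\bC^{n+2}$ by two equations with general quadratic parts. The link of that singularity is a circle bundle over a smooth intersection of two quadrics of odd dimension $n-1$. The middle cohomology of this intersection is primitive and non-zero, so the link is not a rational homology sphere.
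\end{proof}

\section{The principal component}\label{S:P}

\begin{voi}\label{V:pc}
Let $X_0\subset U=\bC^{n+1}$ be an isolated hypersurface double point whose quadratic part $q$ has rank $\ge3$. Let $Q=\{q=0\}\subset U$ be its tangent cone, and $\pi_0:Y_0\to X_0$ any resolution. The blowing-up $\widehat X_0$ of the origin has reduced and irreducible exceptional divisor $\bP(Q)$. The meromorphic map $\psi:\widehat X_0\dashrightarrow Y_0$ is holomorphic at a general point of $\bP(Q)$.

We call the closure $Z$ of $\psi(\bP(Q))$ the {\it principal component}, and write $c$ for its codimension in $Y_0$. In the terms of Nash \cite{Na}, it is the locus where the general arc through the singular point lifts.
\end{voi}

\begin{lem}\label{L:pc}
At a general point $k\in Z$ there are coordinates $(\zeta,w)$ on $Y_0$, $w=(w_1,\dots,w_c)$, with $Z=\{w=0\}$. The vectors $p_i(\zeta)=(\partial\pi_0/\partial w_i)(\zeta,0)$ are linearly independent, and
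\begin{itemize}
\item[$(*)$] the map $(\zeta,w)\mapsto\sum w_ip_i(\zeta)$ takes values in $Q$, and is a local isomorphism at $(k,w)$ for general $w$.
\end{itemize}
\end{lem}

\begin{proof}
Take $k=\psi(b)$, where $\bP(Q)\to Z$ is a submersion at $b$ and $Z$ is smooth at $k$. The map in $(*)$ is the limit of $s^{-1}\pi_0(\zeta,sw)$ as $s\to0$, so it takes values in $Q$.

Near $b$ the map $\widehat X_0\to U$ has the form $(\theta,s)\mapsto s\theta+O(s^2)$, where $\theta$ runs through a local section of $Q\setminus\{0\}\to\bP(Q)$. Write $\psi(\theta,s)=(\zeta(\theta)+O(s),\,sw(\theta)+O(s^2))$. Applying $\pi_0$ we get $\theta=\sum w_i(\theta)p_i(\zeta(\theta))$. So $s\theta\mapsto(\zeta(\theta),sw(\theta))$ is a right inverse of the map in $(*)$. Source and target have dimension $n$, which proves $(*)$. The independence of the $p_i$ follows.
\end{proof}

\begin{rem}\label{R:ord}
(a) The space $P_\zeta$ spanned by the $p_i(\zeta)$ is the image of $d\pi_0$, and it is isotropic for $q$. Near $k$ we have $\pi_0^{-1}(0)=Z$, so $Z$ is a component of this fiber. For $w$ we may take the pull-backs of any $c$ linear forms which are coordinates on $P_k$. We shall always do so.

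(b) Suppose that a germ $\{w=0\}\subset\pi_0^{-1}(0)$ of codimension $c$ satisfies $(*)$. Substitute $sw$ for $w$ and take leading terms in $s$. We see that for $h\in\cO_{X_0,0}$ the order of $h\circ\pi_0$ along this germ is the order of $h$ at $0$. In the same way, if $\omega$ generates $\omega_{X_0}$, then $\pi_0^*\omega$ has order $n-1-c$ along the germ, because the residue form of $Q$ is homogeneous of degree $n-1$.
\end{rem}

Now let $\pi:Y\to X\subset U\times\Delta$ be a simultaneous resolution with special fiber $\pi_0$. We extend the coordinates to $(\zeta,w,t)$, and also write $\pi$ for the induced map to $U$. The next lemma is the place where properness restricts the shape of $\pi$ near $k$.

\begin{lem}\label{L:move}
Let $V\subset U^*$ be a space of linear forms whose only common zero on $X_0$ is the origin. Suppose that there are $r\ge1$ and a holomorphic map $\zeta\mapsto v(\zeta)\in U$ such that
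$$\xi(\pi(\zeta,0,t))=t^r\xi(v(\zeta))+O(t^{r+1})\quad\text{for all }\xi\in V .$$
If $\xi\in V$ vanishes on $P_k$, then the differentials at $k$ of the functions $\xi(v),\xi(p_1),\dots,\xi(p_c)$ on $Z$ are linearly dependent.
\end{lem}

\begin{proof}
Assume that they are independent. By the implicit function theorem, every $\xi'\in V$ near $\xi$ has the same properties at some point near $k$. So, by Sard's theorem, we may assume that $h=\xi\circ\pi$ has no critical point on $Y_0\cap\{h=0\}$ outside $\pi_0^{-1}(0)$.

Near $k$ write $h=t^rh_0+\sum w_ih_i$, where $h_0,h_1,\dots,h_c$ restrict on $Z$ to $\xi(v),\xi(p_1),\dots,\xi(p_c)$. We change the coordinates $\zeta$ so that the first $c+1$ of them are $h_0-h_0(k),h_1,\dots,h_c$. Fix a small $\delta>0$, and consider the discs
$$\Lambda_{\gamma,t}=\{\zeta=(\gamma,0,\dots,0),\ |w|\le\delta\}\subset Y_t .$$
On $\Lambda_{\gamma,t}$ the function $h$ has the constant value $t^r(h_0(k)+\gamma)$.

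The disc $\Lambda_{0,0}$ meets $\pi_0^{-1}(0)$ only at $k$. Choose $\varepsilon>0$ less than the minimum of $|\pi|$ on its boundary. Choose it also to be a regular value of $|\pi|$ on $Y_0$ and on $Y_0\cap\{h=0\}$. Put $N_t=Y_t\cap\{|\pi|\le\varepsilon\}$. There is $\eta>0$ such that the following hold for all small $t$ and $\gamma$.
\begin{itemize}
\item $N_t$ is a compact manifold with boundary, disjoint from $\partial\Lambda_{\gamma,t}$.
\item The restriction of $h$ to $\partial N_t$ is a submersion over $\{|h|<2\eta\}$.
\item A small displacement of $Z$ gives a cycle $Z_t$ in the interior of $N_t$, on which $|h|<\eta$, with intersection number $Z_t\cdot\Lambda_{\gamma,t}=1$.
\end{itemize}

Fix a small $t\ne0$. The holomorphic function $h$ has finitely many critical values on the compact set $N_t$. Choose $\gamma$ so that $\alpha=t^r(h_0(k)+\gamma)$ is a regular value. Inside the disc of radius $2\eta$, join $\alpha$ by a path of regular values to some $\alpha'$ with $|\alpha'|>\eta$. Lifting a vector field along this path, we get an isotopy of $N_t$ that carries the level $\alpha'$ onto the level $\alpha$. It moves $Z_t$ to a homologous cycle which misses the level $\alpha$, and therefore misses $\Lambda_{\gamma,t}$. This contradicts $Z_t\cdot\Lambda_{\gamma,t}=1$.
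\end{proof}

\begin{pro}\label{P:half}
Let $n=2m\ge4$ and $N\ge1$. Let $X$ be one of the families
$$q(x)=t^N\quad(x\in\bC^{n+1}),\qquad\qquad q(x)+y^3=t^N\quad(x\in\bC^{n}),$$
with $q$ non-degenerate in $x$. For any simultaneous resolution of $X$, the principal component of the special fiber has dimension $m$.
\end{pro}

\begin{proof}
Let $\rho$ be the number of variables $x$, let $\langle\ ,\ \rangle$ be the bilinear form of $q$ on $U$, and $K$ its kernel. So $K$ is the $y$-axis in the second case. In the first case $K=0$, and the terms involving $y$ are to be omitted below.

No arc on $q(x)+y^3=0$ has $y$ of order one and $x$ of order $\ge2$. Hence $P_k\cap K=0$. As $P_k$ is isotropic, $c\le m$. Also, we may take the $w_i$ among the coordinates $x$. We assume that $c<m$, so that $\rho\ge2c+2$, and seek a contradiction.

\smallskip
{\it Step 1: the vector $v$.} Differentiating the equation of $X$ with respect to $w_i$ we obtain
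$$(1)\qquad 2\langle x,\partial x/\partial w_i\rangle+3y^2\,\partial y/\partial w_i=0 .$$
In the second case, by $(*)$, some $\partial y/\partial w_i$ is a unit at the general point $k$. If $x(\zeta,0,t)$ were identically zero, then $y(\zeta,0,t)$ would be too, by (1), and we would get $t^N=0$. So
$$x(\zeta,0,t)=t^rv(\zeta)+O(t^{r+1})$$
with $r\ge1$ and, $k$ being general, $v(k)\ne0$. We regard $v$ as a vector of $U$ with $y(v)=0$. Its $w$-coordinates vanish, so $v(k)\notin P_k+K$.

By (1) we can write $\frac32y(\zeta,0,t)^2=t^r\lambda(\zeta)+O(t^{r+1})$, and then
$$(2)\qquad\langle v,p_i\rangle+\lambda\,y(p_i)=0,\qquad i=1,\dots,c .$$
We claim that $\lambda$ is constant. If it is not identically zero, then $y(\zeta,0,t)^3$ has order $3r/2$ in $t$. On the other hand $y^3-t^N=-q(x)=O(t^{2r})$ on $\{w=0\}$. So $N=3r/2$, and the leading coefficient of $y(\zeta,0,t)$ is a cube root of unity. This proves the claim.

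\smallskip
{\it Step 2: the form $\xi$.} After a linear change of $w$, we may assume that $(*)$ holds at $w=(1,0,\dots,0)$. From now on all vectors are evaluated at $k$, and $P=P_k$. Since the tangent space of $Q$ at $p_1$ is $p_1^\perp$, the derivative of $p_1$ gives an isomorphism
$$\varphi:T_kZ\longrightarrow p_1^\perp/P .$$

Put $\theta=\langle v,\cdot\rangle+\lambda y$. The $c+1$ forms $\langle p_1,\cdot\rangle,\dots,\langle p_c,\cdot\rangle,\theta$ vanish on $P$, by (2). They are independent. For the first $c$ this is because $P\cap K=0$. If $\lambda\ne0$, then $\theta$ is the only one that is non-zero on $K$; if $\lambda=0$, we use $v\notin P+K$. The forms vanishing on $P+K$ make up a space of dimension $\rho-c\ge c+2$. So one of them, say $\nu$, is independent of the previous $c+1$. It follows that
$$(3)\qquad \nu,\ \langle p_2,\cdot\rangle,\ \dots,\ \langle p_c,\cdot\rangle,\ \theta\quad\text{are independent on }p_1^\perp/P .$$

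Take $\xi=\langle p_1,\cdot\rangle+\epsilon\nu$, with $\epsilon\ne0$ small. It vanishes on $P+K$. Differentiate the identities $\langle p_1,p_i\rangle=0$ and (2) along $Z$, remembering that $\lambda$ is constant. We find, at $k$,
\begin{align*}
d\,\xi(p_1)&=\epsilon\,\nu\circ\varphi,\\
d\,\xi(p_i)&=-\langle p_i,\cdot\rangle\circ\varphi+O(\epsilon)\qquad(i\ge2),\\
d\,\xi(v)&=-\theta\circ\varphi+O(\epsilon).
\end{align*}
By (3) these differentials are independent. This contradicts Lemma \ref{L:move}, applied to the space $V$ of linear forms in $x$.
\end{proof}

\section{The case of $E_8$}\label{S:E}

\begin{voi}\label{V:set}
In this section $n=2m\ge4$, and $X\to T$ is the pull-back of \ref{V:ade}\,(1) by a finite surjective map $T\to\fh$, with $T$ normal. For the moment $R$ is arbitrary. We view the roots as functions on $T$. A singular point of a fiber is {\it elementary} if it is of type $A_1$ or $A_2$.

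Let $p$ be a singular point of a fiber, and $L\subset X$ a $T$-smooth germ at $p$ of relative dimension $m$. Intersection with $L_t$ in the Milnor fiber of $p$ defines a homomorphism
$$\chi_L:\bZ R_p\to\bZ .$$
It does not depend on the smooth fiber used, since $T$ is normal. Let $p'$ be a singular point of a nearby fiber, close to $p$. The restriction of $\chi_L$ to $\bZ R_{p'}$ is zero if $p'\notin L$. Otherwise it is the homomorphism defined by the germ of $L$ at $p'$.
\end{voi}

\begin{lem}\label{L:chi}
If $p$ is a node, with roots $\pm\beta$, then $\chi_L(\beta)=\pm1$. If $p$ is of type $A_2$, then $\chi_L\ne0$.
\end{lem}

\begin{proof}
Let $p$ be a node and $I(L)=(g_0,\dots,g_m)$. Write the equation of $X$ as $F=\sum g_ih_i$. The Hessian is non-degenerate, so after renumbering $g_0,\dots,g_m,h_1,\dots,h_m$ are relative coordinates. Expand $h_0=\sigma(t)+eg_0+\sum_{i\ge1}(a_ig_i+b_ih_i)$. Then
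$$F=g_0(e'g_0+\sigma)+\sum_{i\ge1}(g_i+b_ig_0)(h_i+a_ig_0),\qquad e'=e-\sum a_ib_i,$$
and $e'$ is a unit, again by non-degeneracy. So in suitable coordinates
$$e'F=G_0(G_0+\sigma)+\sum_{i\ge1}G_iH_i,\qquad L=\{G_0=\dots=G_m=0\}.$$
On a smooth fiber we rescale so that $\sigma=-1$. The vanishing sphere is given by $0\le G_0\le1$, $H_i=\overline{G_i}$. It meets $L$ transversally in one point.

Let $p$ be of type $A_2$. By the splitting lemma the equation is $q(x)+g(y,t)$, where $g=y^3$ on the fiber of $p$. As in the proof of \ref{P:half}, the tangent space of the fiber of $L$ projects isomorphically to a maximal isotropic subspace of the $x$-space. So we may assume that $q=\sum x_i'x_i''$, and that the $x_i'$ are relative coordinates on $L$. Differentiating the equation along $L$ we get $x_i''=-g_y\,\partial y/\partial x_i'$ on the section $\{x'=0\}$ of $L$. Thus this section meets the singular locus of the fibers wherever $g_y$ vanishes on it. That happens at $p$, hence over a hypersurface of $T$. Over a general point of the hypersurface all singular points are nodes. By the first case, $\chi_L\ne0$.
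\end{proof}

\begin{voi}\label{V:inv}
{\it Two invariants.} Let $\pi:Y\to X$ be a simultaneous resolution, and $p\in X_t$ an elementary point. By \ref{R:basic}\,(a) and \ref{P:half}, the principal component $Z_p\subset Y_t$ has dimension $m$. Let $Z_p^\circ$ be the dense Zariski open subset where $d\pi_t$ has rank at least $m$. There $Z_p$ is smooth and coincides with $\pi_t^{-1}(p)$.

A {\it slice} for $p$ is a $T$-smooth germ $\Lambda\subset Y$ of relative dimension $m$, transversal to $Z_p$ at a point of $Z_p^\circ$. The map $\pi$ embeds it in $X$, and we put
$$\chi_p=\chi_{\pi(\Lambda)} .$$
Since $Z_p^\circ$ is connected, any two slices are joined by families of slices. So $\chi_p$ does not depend on $\Lambda$.

From now on assume that $\pi$ is projective, and fix a $\pi$-very ample sheaf $\cL$. The local ring of $X_t$ at $p$ is factorial (\ref{V:conv}). Hence, near $\pi_t^{-1}(p)$, we have $\cL|_{Y_t}\cong\cO(-D)$ for a unique $\pi_t$-exceptional divisor $D$. We let $a(p)$ be the multiplicity of $D$ along $Z_p$.
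\end{voi}

\begin{pro}\label{P:spec}
Let $p\in X_t$ be elementary and $\beta\in R_p$. Let $s\mapsto t(s)$ be a holomorphic disc in $\{\beta=0\}\subset T$, with $t(0)=t$, such that $p(s)=p_\beta(t(s))$ is a node for $s\ne0$. Then, for small $s\ne0$:
\begin{itemize}
\item[(a)] if $\chi_p(\beta)\ne0$, then $a(p(s))=a(p)$ and $\chi_{p(s)}(\beta)=\chi_p(\beta)$;
\item[(b)] if $\chi_p(\beta)=0$, then $a(p(s))<a(p)$.
\end{itemize}
\end{pro}

\begin{proof}
Let $\pi':Y'\to X'$ be the pull-back of $\pi$ to the disc. The section $p(s)$ is holomorphic, and we translate it to the origin. The hypersurface $X'$ is singular at most along this section, so it is factorial at $p$. Hence $\pi'_*\cL$ is isomorphic to an ideal $\fa$ whose zero set has codimension $\ge2$. Then $Y'$ is the blowing-up of $\fa$, and $\fa\cO_{Y'}=\cO(-D)\cong\cL$, where $D$ is an effective $\pi'$-exceptional divisor. Every point of $D$ lies on a positive-dimensional fiber of $\pi'$, so each $D_s$ is an exceptional divisor on $Y'_s$. By \ref{R:ord}\,(b), $a(p(s))$ is the order at the origin of $\fa\cO_{X'_s}$. In particular it has a constant value $a'\le a(p)$ for small $s\ne0$.

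We shall prove two implications:

(i) if $a'=a(p)$, then $\chi_{p(s)}(\beta)=\chi_p(\beta)$;

(ii) if $\chi_p(\beta)\ne0$, then $a'=a(p)$.

\noindent Since $\chi_{p(s)}(\beta)=\pm1$ by \ref{L:chi}, they give (a) and (b).

\smallskip
{\it Proof of (i).} Let $\widehat X'$ be the blowing-up of $X'$ along the section. All the $p(s)$ are double points, so its fibers are the blowing-ups $\widehat X_s'$ of \ref{V:pc}. Let $e$ be a local equation of the exceptional divisor. Then $\fa\cO_{\widehat X'}=e^{a'}\mathfrak b$ for some ideal $\mathfrak b$. The equality $a'=a(p)$ says that $\mathfrak b$ is the unit ideal at a general point $b$ of the exceptional divisor of $\widehat X_0'$. So $\widehat X'\dashrightarrow Y'$ is holomorphic near $b$.

Let $k\in Z_p^\circ$ be the image of $b$. It follows that $Z_{p(s)}$ has points tending to $k$ as $s\to0$. Take coordinates $(\zeta,w,s)$ at $k$ as in \ref{R:ord}\,(a). In this chart $Z_{p(s)}$ is a non-empty closed analytic set of dimension $m$, contained in the polydisc $\{w=0\}$ of $Y'_s$. So it is the whole polydisc. Hence a slice for $p$ at $k$ is also a slice for $p(s)$, and (i) follows.

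\smallskip
{\it Proof of (ii).} Take relative coordinates $(\zeta,w)$ on $Y$ at a general $k\in Z_p$. The sets $\{\zeta=\text{constant}\}$ are slices for $p$. As $\chi_p(\beta)\neq0$, the image of each of them contains $p(s)$, by \ref{V:set}. On $Y'$, after our translation, this means that $\pi'(\zeta,0,s)=0$.

Property $(*)$ of \ref{L:pc} is open, so it holds for $Z'_s=\{w=0\}\subset Y'_s$ for all small $s$. By \ref{R:ord}\,(b), the multiplicity of $D_s$ along $Z_s'$ is $a(p(s))$. Let $J$ be the divisor of the pull-back to $Y'$ of a generator of $\omega_{X'/\Delta}$. By the same remark, $J_s$ has multiplicity $m-1$ along $Z'_s$ for all small $s$, including $s=0$.

The fibers $X'_s$ have terminal singularities. So $J$ is effective, and its support contains that of $D$. For each component $E$ of $J$, the multiplicity of $E_s$ along $Z_s'$ is upper semicontinuous in $s$. A linear combination of these multiplicities with positive coefficients is constant, so each of them is constant. Hence the multiplicity of $D_s$ along $Z'_s$ is constant, which proves (ii).
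\end{proof}

\begin{pro}\label{P:min}
If $X\to T$ has a projective simultaneous resolution, there is a non-zero homomorphism $\chi:\bZ R\to\bZ$ with $\chi(R)\subset\{0,1,-1\}$. In particular, $R\ne E_8$.
\end{pro}

\begin{proof}
Consider the finitely many pairs $(G,\beta)$, where $\beta\in R$ and $G$ is an irreducible component of $\{\beta=0\}\subset T$. The points $t\in G$ for which $p_\beta(t)$ is a node form a dense Zariski open set, and any two of them are joined in this set by a chain of holomorphic discs. By \ref{L:chi} and \ref{P:spec}\,(a), the numbers $a(p_\beta(t))$ and $\chi_{p_\beta(t)}(\beta)$ are constant there. Call them $a(G)$ and $\epsilon(G,\beta)=\pm1$. Let $a^*$ be the largest of the $a(G)$, and define
$$\chi(G,\beta)=\begin{cases}\epsilon(G,\beta)&\text{if }a(G)=a^*,\\ 0&\text{otherwise.}\end{cases}$$

Let $p\in X_t$ be elementary, let $\beta\in R_p$, and let $G$ be a component of $\{\beta=0\}$ through $t$. Apply \ref{P:spec} to a general disc in $G$ through $t$. We get $a(G)\le a(p)$, with equality exactly when $\chi_p(\beta)\ne0$, and in that case $\epsilon(G,\beta)=\chi_p(\beta)$. Since $\chi_p\ne0$, equality holds for some pair, so $a(p)\le a^*$. Consequently
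$$(1)\qquad\chi(G,\beta)=\begin{cases}\chi_p(\beta)&\text{if }a(p)=a^*,\\ 0&\text{if }a(p)<a^*.\end{cases}$$

Suppose that two components $G,G'$ of $\{\beta=0\}$ meet in a set of codimension two in $T$. At a general point $t$ of this set the vanishing roots span a space of dimension $\le2$, so $p_\beta(t)$ is elementary. By (1), $\chi(G,\beta)=\chi(G',\beta)$. By the connectedness theorem in \ref{V:conv}, it follows that $\chi(\beta):=\chi(G,\beta)$ does not depend on $G$. Clearly $\chi(-\beta)=-\chi(\beta)$, and $\chi$ is not identically zero.

Let $\alpha$, $\beta$ and $\alpha+\beta$ be roots. Take $t\in T$ over a general point of $\{\alpha=\beta=0\}\subset\fh$. The fiber $X_t$ has a point of type $A_2$ whose root system contains the three roots. So (1) gives $\chi(\alpha+\beta)=\chi(\alpha)+\chi(\beta)$. Every positive root that is not simple is the sum of a positive root and a simple one. Hence $\chi$ extends linearly to $\bZ R$.

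Finally, choose a base of $R$ on which $\chi\ge0$. For $E_8$, all the coefficients of the highest root are $\ge2$. So $\chi$ would be $\ge2$ on this root, which is impossible.
\end{proof}

Propositions \ref{P:alt}, \ref{P:res}, \ref{P:simple} and \ref{P:min} together give our main result.

\begin{thm}\label{T:main}
Let $X_0$ be an icis of dimension $n\ge3$.
\begin{itemize}
\item[(a)] $X_0$ satisfies (SR) if and only if $n$ is even and $X_0$ is of type $A_\mu$, $D_\mu$, $E_6$ or $E_7$.
\item[(b)] $X_0$ satisfies (SA) if and only if $n$ is even and $X_0$ is of type $A_\mu$, $D_\mu$, $E_6$, $E_7$ or $E_8$. The alteration can then be taken projective of degree two.
\end{itemize}
In both cases the Weyl cover of the semiuniversal base is a sufficient base change.
\end{thm}

\section{Fourfolds and algorithms}\label{S:X}

In dimension four the obstruction appears on every smoothing, and projectivity is not needed.

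\begin{pro}\label{P:four}
No smoothing over a disc of the singularity $x^2+y^3+z^5+u_1v_1=0$ has a simultaneous resolution.
\end{pro}

\begin{proof}
Suppose that the smoothing $X=\{F=0\}\subset U\times\Delta$ has one. We use the notation of section \ref{S:P}.

Assume first that $c\ge2$. Then $X_0$ contains a smooth surface germ whose tangent plane lies in $P_k$ and contains a general vector of $Q$. This plane is isotropic for $x^2+u_1v_1$, so it projects onto an isotropic line of the $(x,u_1,v_1)$-space. After an orthogonal change of coordinates this line is the $v_1$-axis. Cutting the surface by $v_1=0$ we get an arc with $x^2+y^3+z^5=0$, on which $x$ has order $\ge2$ and $y$ or $z$ has order one. Comparing orders shows that this is impossible.

So $c=1$, and $w$ is a single linear form; write $p=p_1$. For a germ $\sigma:(\Delta,0)\to(U,0)$, let $r(\sigma)\ge1$ be the order in $t$ of
$$\pi\bigl(\zeta,w(\sigma(t)),t\bigr)-\sigma(t),$$
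for general $\zeta$. Then $F(\sigma(t),t)$ is divisible by $t^{r(\sigma)}$. So are the partial derivatives of $F$ along $U$ at $(\sigma(t),t)$, because $dF$ annihilates $\partial\pi/\partial w$ and the vectors $p(\zeta)$ span $U$. The ideal generated by $F$ and these derivatives contains a power of $t$, since $X$ is a smoothing. Hence $r(\sigma)$ is bounded. Translate the coordinates so that its maximum $r$ is attained at $\sigma=0$, and write $\pi(\zeta,0,t)=t^rv(\zeta)+O(t^{r+1})$.

Both $dp$ and $dv$ take values in the hyperplane $\{w=0\}$. Any linear form $\xi$ on this hyperplane extends to a form on $U$ vanishing on $p(k)$. By \ref{L:move}, the forms $\xi\circ dv$ and $\xi\circ dp$ are dependent, for all $\xi$ and at every point near $k$. By $(*)$, $dp$ is injective, of rank three. Therefore $dv=\kappa\,dp$ for some function $\kappa$. Then $d\kappa\wedge dp=0$, so $\kappa$ is constant, and $v=\kappa p+v_0$ with $v_0\in U$ constant. Now $w(v_0)=-\kappa$, and $\sigma=t^rv_0$ has $r(\sigma)>r$. This is a contradiction.
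\end{proof}

\begin{voi}\label{V:alg}
{\it Comparison with algorithmic equiresolution.} An algorithmic equiresolution, in the sense of \cite{ENV} and \cite{N2}, is preserved by the automorphisms of the embedded family. No simultaneous resolution of a family $X\to T$ as in \ref{V:set} has this property. Indeed, the involution $x\mapsto-x$ of \ref{V:ade}\,(1) fixes each node $p$ and reverses its vanishing cycle $\beta$. If it lifted to $Y$, it would preserve $Z_p$ and permute the slices for $p$. We would then have $\chi_p(\beta)=-\chi_p(\beta)$, contrary to \ref{L:chi}. Thus, in every even dimension $n\ge4$, the families of Theorem \ref{T:main}\,(a) can be resolved simultaneously, but not by any procedure that commutes with isomorphisms.
\end{voi}

\end{document}
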